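# Exact corner exponent of Ising cubes with strong surface couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ising cubes with ferromagnetic nearest-neighbor interactions are studied at the surface transition, for weak but nonzero bulk coupling. The corner magnetization is proved to vanish with a non-universal exponent $\beta_3$, which is tied to the edge exponent $\beta_2$ by the coupling-independent relation
$$\beta_3=\sqrt{2\beta_2}-\frac2\pi\arcsin\Big[\tfrac12\sin\big(\pi\sqrt{2\beta_2}\big)\Big].$$
The proof combines an analysis of lattice fermions on a cone with a convergent renormalization group. The result is compared with Monte Carlo estimates and with planar stars of defect lines.

## I. Introduction

If its surface couplings are strong enough, a three-dimensional Ising magnet orders at the surface while the interior is still disordered. At this surface transition, the magnetizations $m_1,m_2,m_3$ of faces, edges and corners vanish with exponents $\beta_1,\beta_2,\beta_3$. Pleimling and Selke found by simulation that $\beta_2$ [1] and $\beta_3$ [2] vary with the couplings near the edges. They viewed an edge as a defect line in a two-dimensional Ising model [3], and a corner as a planar star of three such lines, solved by Henkel, Patkós and Schlottmann [4]. The agreement was approximate. A later review [5] remarks that a refined analysis should place the lines on a cone; see [6] for cones and stars. To our knowledge, neither an exact value of $\beta_3$ nor a proof of its non-universality has been published.

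Rigorous work has approached the problem from two sides. Ge, Li, Mei and Xia [7] proved sharpness of the surface transition and list its critical behavior as open. For weakly non-integrable two-dimensional Ising models, there are results on energy correlations [8], boundaries [9] and bulk spin correlations [10]. They do not include marginal defect lines or conical points.

Here we determine $\beta_3$ in the three-dimensional model of [2] when the bulk coupling is small. The edge couplings need not be close to the surface coupling. The formula is the one suggested by [4] once the full angle $2\pi$ is replaced by $3\pi/2$. The main task is to prove that it holds on the lattice, and that the interior spins change only one parameter in it.

## II. Model, method and results

### A. Model and main result

Spins $S_i=\pm1$ occupy a cube of $L^3$ sites with free boundaries, and
$$\mathcal H=-\sum_{\langle ij\rangle}J_{ij}S_iS_j .$$
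As in [2], $J_{ij}$ equals $J_e$ along an edge, $J_{es}$ between an edge site and a face site, $J_s$ on the other surface bonds, and $J_b$ on bonds with an interior site.

Also following [2], $m_i$ is the limit $L\to\infty$ of $\langle SS'\rangle^{1/2}$. The two spins sit at antipodal *marked* sites: face centers ($i=1$), edge midpoints ($i=2$) or corners ($i=3$). All statements hold for both the upper and the lower limit.

Put $x_c=\sqrt2-1=e^{-2K_c}$. For reduced edge couplings $K_e,K_{es}$ define $a$ and $\varphi\in(-\pi/2,\pi/2)$ by
$$e^{a}=\tan\Big(\frac\pi4+\frac\varphi2\Big)=\frac{e^{2K_e}\tanh^2K_{es}}{x_c}.\tag{1}$$
Let $\varphi_0$ be the value at $K_e=K_cJ_e/J_s$, $K_{es}=K_cJ_{es}/J_s$.

**Theorem.** *Fix $J_s,J_e,J_{es}>0$ with $\varphi_0>-\pi/4$, and let $v=J_b/J_s\ge0$ be sufficiently small. There are $T_s$ and $\varphi=\varphi_0+O(v^2)$ such that $m_i=0$ for $T\ge T_s$, and $m_i=t^{\beta_i+o(1)}$ as $t=1-T/T_s\downarrow0$, where*
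$$\beta_1=\frac18,\qquad \beta_2=\frac12\Big(\frac12-\frac\varphi\pi\Big)^2,\qquad \beta_3=\frac12-\frac\varphi\pi-\frac2\pi\arcsin\frac{\cos\varphi}2 .\tag{2}$$
*In particular,*
$$\beta_3=\sqrt{2\beta_2}-\frac2\pi\arcsin\Big[\tfrac12\sin\big(\pi\sqrt{2\beta_2}\big)\Big].\tag{3}$$

The hypothesis allows every $J_e>0$ if $J_{es}\ge J_s$, and every $J_{es}\ge0.62J_s$ if $J_e=J_s$. Since $\beta_3$ is strictly decreasing in $\varphi$, it is non-universal. For equal surface couplings, $\beta_3=1/6+O(v^2)$.

Parts B–D solve a reference model, the surface alone. Parts E–G reduce the cube to it.

The corners and the marked sites are called *singular points*. We write $\|\cdot\|_B$ for the $\ell^2$ norm on $B$, and $\lesssim$ for an inequality up to a constant. Constants are uniform for edge couplings near the given ones; in compactness arguments we let these couplings converge along a subsequence.

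### B. Fermions on the surface

Label the sides of each surface plaquette $P$ counterclockwise by $k$, and attach variables $\psi_k(P)$ with $\psi_{k+4}=-\psi_k$. If $P'$ is the neighbor across side $k$, with labels carried over by parallel transport, put $\psi_k^*=\psi_{k+2}(P')$. Define a real antisymmetric matrix by
$$(D\psi)_k=b_k-x\psi_k^*,\qquad b_k=\psi_{k+1}-\psi_{k+2}+\psi_{k+3},\tag{4}$$
where $x=e^{-2K}$ is the weight of the bond. In the action $\frac12\psi D\psi$, the weight $x_e$ multiplies $E_e=\psi_k^*\psi_k$.

One sign per bond remains free. The Pfaffian solution of planar Ising models [11] states that, for suitable signs, $\mathrm{Pf}\,D$ is proportional to the sum over domain-wall configurations with weights $x_e$. Reversing the signs along a path between the marked sites gives the *twisted* matrix, and $\mathrm{Pf}\,D^{\rm tw}/\mathrm{Pf}\,D=\langle SS'\rangle$ for the surface alone. Moving the path is a gauge transformation.

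The signs can be identified through the variables
$$\chi_{k+1/2}=\psi_k+b_k=\psi_{k+1}-b_{k+1}$$
at the vertices of $P$. At $x=1$ the Pfaffian is nonzero only without twists, and $D\psi=0$ says that $\chi$ is transported unchanged around each site. So after one counterclockwise turn around a site with $d$ neighbors, $\psi_{k+d}$ returns as $-\psi_k$ at an ordinary site and as $+\psi_k$ at a twisted one.

Let $D_0$ have weight $x_c$ in the faces and edge couplings close to the given ones. From now on $\varphi$ is its parameter (1). Let $D_\mu=D_0+\mu M$ have all weights lowered by a small $\mu\ge0$.

In a face, write $\psi_k=\mathrm{Re}(\omega^kF+\omega^{3k}G)$ with $\omega=e^{i\pi/4}$. The map $\psi\mapsto b$ multiplies $F$ by $ix_c$ and $G$ by $i(\sqrt2+1)$. The component $G$ is massive. On slowly varying $F$, the $F$-component of $D_\mu$ is
$$\mathcal DF+i\mu F,\qquad \mathcal DF=ix_c\,\overline{\bar\partial F}.$$

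The following function is due to Smirnov, and to Chelkak for general weights [12].

**Lemma 1.** *If $D\psi=0$ on a disc, which may contain a singular point, there is a function $H$ on the disc with*
$$H(P')-H(P)=(1-x^2)(\psi_k^2-\psi_k^{*2}).$$
*At a local minimum $P$ of $H$, one has $\psi(P)=0$ and $H(P')=H(P)$ for all neighbors. In the faces of the reference model, $H$ is superharmonic.*

*Proof.* The increment equals $\chi(P)^2-\chi(P')^2$ at either end of the common bond, so it sums to zero around every site.

At a local minimum, $\chi_{k-1/2}\chi_{k+1/2}=\psi_k^2-b_k^2\ge(1-x^2)\psi_k^2$ for each $k$. The product of these four numbers is $-\prod\chi^2\le0$. Hence one of them vanishes, together with both its factors, and then all $\chi$ vanish. Superharmonicity follows from $\sum b_k^2\ge x_c^2\sum\psi_k^2$ and $x\le x_c$. ∎

Next, unfold two faces into an infinite plane with a horizontal edge, called the *wedge*. Let $y_n$ be the weight of the vertical bonds in plaquette row $n$, and $x_n$ the weight between rows $n$ and $n+1$. At horizontal momentum $q$, eliminating $\psi_0,\psi_2$ from (4) leaves, on $(\psi_1,\psi_3)$,
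$$\begin{pmatrix}-i\kappa&Q\\-Q^T&i\kappa\end{pmatrix},\qquad (Qf)_n=\tau_nf_n-x_nf_{n+1},$$
$$\kappa_n=\frac{2y_n\sin q}{|1+y_ne^{iq}|^2},\qquad \tau_n=\frac{1-y_n^2}{|1+y_ne^{iq}|^2}.$$
After a sign change of the second row, this is a real symmetric matrix minus $i\kappa$. It is therefore bounded below by $\min|\kappa_n|$. At $q=\pi$, $Q$ is invertible because $\tau_n>1>x_n$. Thus $\|D(q)\psi\|\gtrsim|q|\,\|\psi\|$, and consequently $\|D(0)\psi\|\lesssim\|D(q)\psi\|$.

At $q=0$, bounded diagonal factors turn $Q$ into the operator without an edge, which is bounded below by a multiple of $\mu$. For $\mu=0$ there are two bounded zero modes. Crossing the edge upward multiplies $\psi_3$ by $\prod\tau_n/x_n=e^a$, and $\psi_1$ by $e^{-a}$.

Let $\Phi$ be $(\psi_1,\psi_3)$ divided by these zero-mode profiles. Let $\eta$ be the components $k=0,2$ of $D_0(0)\psi$; in a face, $\eta$ is equivalent to $G$. The map $\psi\mapsto(\Phi,\eta)$ is boundedly invertible, and we have shown
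$$\|\nabla\Phi\|+\|\eta\|\lesssim\|D_0\psi\|,\qquad \mu\|\psi\|\lesssim\|D_\mu\psi\|.\tag{5}$$

For fields other than $\Phi$, let $\nabla$ denote nearest-neighbor differences. We omit those within distance 5 of a singular point, and transverse ones within distance 5 of an edge. Let $B$ be a ball of radius $R$ such that $2B$ contains no singular point and meets at most one edge. With a cutoff, (5) gives
$$\|\nabla\psi\|_B+\|\nabla\Phi\|_B+\|\eta\|_B\lesssim\|D_0\psi\|_{2B}+R^{-1}\|\psi\|_{2B}.\tag{6}$$
Apply this also to the difference of $\psi$ parallel to the edge, and use the one-dimensional Sobolev inequality in each direction. If $(\|\psi\|+R\|D_0\psi\|+R^2\|\nabla D_0\psi\|)_{2B}\le R$, then on balls $B'\subset B$ of radius $R'$,
$$|\psi|\lesssim1,\qquad \operatorname{osc}_{B'}\Phi+\|\eta\|_{B'}+\|D_0\psi\|_{B'}\lesssim(R'/R)^{1/2}.\tag{7}$$

### C. The cone

Near a singular point, the surface is a cone with $n$ edges separated by an angle $\theta$. For a corner, $(n,\theta)=(3,\pi/2)$. For an edge site, $(n,\theta)=(2,\pi)$. A face site is the latter case with $\varphi=0$.

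Consider fields with $\|\psi\|+\rho\|D_0\psi\|\lesssim\rho$ on regions dilated by $\rho\to\infty$. By (6), a subsequence converges locally in $L^2$ away from the apex, with $G\to0$ and $\Phi\in H^1$. Put
$$g=g_1+ig_2=r^{1/2}e^{i\vartheta/2}F .$$
By Part B, $g$ is periodic around a twisted apex and antiperiodic otherwise. Across an edge, $g_1\pm g_2$ is multiplied by $e^{\pm a}$. On the real space $L^2(dr\,d\vartheta)$,
$$\mathcal D=\tfrac12x_c\,\sigma(\partial_r-A/r),\qquad A=-i\partial_\vartheta,$$
where $\sigma$ exchanges $g_1$ and $g_2$. For exact solutions, (7) shows that $H/\rho$ converges locally uniformly off the apex. The limit inherits the minimum principle, and up to a positive factor
$$r\partial_rH=g_1^2-g_2^2,\qquad \partial_\vartheta H=-2g_1g_2.\tag{8}$$

The operator $A$ is self-adjoint and anticommutes with $\sigma$. Solutions of $\mathcal Dg=0$ are sums of modes $r^\varepsilon f_\varepsilon(\vartheta)$, with $Af_\varepsilon=\varepsilon f_\varepsilon$. The transfer matrix over one sector and one edge has determinant 1 and trace $2\cos(\varepsilon\theta)/\cos\varphi$. Hence, with multiplicities,
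$$\varepsilon\in\pm\frac{\gamma_k}\theta+\frac{2\pi}\theta\mathbb Z,\qquad \cos\gamma_k=\cos\varphi\cos\frac{\pi k}n,\qquad 0\le k<2n.\tag{9}$$
Here $k$ is even for a twisted apex and odd otherwise. We take $\gamma_0=\varphi$ and the other $\gamma_k$ in $[0,\pi]$.

In the twisted case, the exponents closest to zero are $\pm p$, where $p=\varphi/\theta>-1/2$. Their modes are $f_p=ie^{ip(\vartheta-\theta/2)}$, repeated in each sector, and $\sigma f_p$. The mode $f_p$ satisfies $|g_2|>|g_1|$ everywhere. All other exponents, in either case, have $|\varepsilon|\ge1/2$. Call $f_p$, and the modes with positive exponents other than this pair, *regular*.

**Lemma 2.** *Let $\mathcal Dg=0$ near the apex, with at most power growth. If $H$ is single-valued and obeys the minimum principle on discs around the apex, only regular modes occur.*

*Proof.* Suppose the lowest exponent present is negative, with angular part $f$. Since $H$ is bounded below, (8) forces $|f_2|\ge|f_1|$ everywhere. The vector $f$ never vanishes, so it stays in one of two opposite quadrants. It is then periodic and not orthogonal to $f_p$, so its exponent is $p$.

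The only possible non-regular term is therefore $c_-r^{-p}\sigma f_p$. Let $c_+$ be the coefficient of $f_p$. Single-valuedness gives $\langle g,\sigma g\rangle=0$, that is, $c_+c_-=0$. If $c_-\ne0$, then $\partial_rH>0$ in every direction near the apex, contradicting the minimum principle. ∎

Fix $s_1<s_0<1/2$, both positive, larger than $-p$, and different from $|p|$, for each of the cones that occur. This is where $\varphi_0>-\pi/4$ is used. Let $B_R$ be the ball around the apex. On the lattice, $r$ means one plus the distance to the apex.

**Lemma 3.** *For $s\in\{s_0,s_1\}$ and $1\le R\le\rho$,*
$$\|\psi\|_{B_R}\lesssim(R/\rho)^{1/2-s}\big(\|\psi\|+\rho\|D_0\psi\|\big)_{B_\rho}.\tag{10}$$
*For $f$ supported in $B_\rho$, the equation $D_0\psi=f$ has a solution, linear in $f$, with*
$$\|r^{-1/2-s}\psi\|\lesssim\rho^{1/2-s}\|f\|.\tag{11}$$

*Proof.* Let $\mathcal A_R$ be the dyadic annuli, the first containing the apex. We claim that, for finitely supported $\psi$,
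$$\sup_RR^{s-1/2}\|\psi\|_{\mathcal A_R}\lesssim\sup_RR^{s+1/2}\|D_0\psi\|_{\mathcal A_R}.\tag{12}$$
Otherwise, take a sequence whose left side is 1 and whose right side tends to 0. If the maximizing radii diverge, rescaling gives a nonzero continuum solution of size $O(r^{-s})$ at both zero and infinity. This is impossible, because $-s$ is not an exponent.

If the radii stay bounded, we obtain a nonzero lattice solution with
$$a_l:=2^{-l/2}\|\psi\|_{\mathcal A_{2^l}}\lesssim2^{-sl}.$$
By (7), $H$ has a limit at infinity, which we set to zero. Lemma 1 gives $H>0$. A positive superharmonic function in a quadrant is bounded below on the diagonal by a power of $r$. Since $H\lesssim\sum_{l'\ge l-1}a_{l'}^2$ on $\mathcal A_{2^l}$, the sequence $2^{Cl}a_l$ is unbounded for some $C>1$.

Choose $\max(0,-p)<s'<s$, and let $l_m$ maximize $a_l\min(2^{C(l-m)},2^{s'(l-m)})$. Then $l_m\to\infty$ as $m\to\infty$. The ratio $a_l/a_{l_m}$ is at most $2^{-s'(l-l_m)}$ for $l\ge l_m$, and at most $2^{C(l_m-l)}$ otherwise. Rescaling at $2^{l_m}$ gives a nonzero solution that satisfies the hypotheses of Lemma 2 and is $O(r^{-s'})$ at infinity. But every regular exponent exceeds $-s'$. This contradiction proves (12).

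A cutoff and summation over annuli give (10). Hahn–Banach duality applied to (12) gives a solution satisfying (11). The solution minimizing the left side of (11) is linear in $f$. ∎

Suppose now that the bound $\|\psi\|+\rho\|D_0\psi\|\lesssim\rho$ holds on a ball containing the apex. By (10), the $L^2$ convergence extends to the apex. By (11) and Lemma 2, the limit is a sum of regular modes and a term that is $O(r^{s_0})$ in mean square. As $s_0>-p$, it has no term $r^{-p}\sigma f_p$. This condition defines a skew-adjoint realization of $\mathcal D$, which we use below.

**Lemma 4.** *For small $\mu>0$ and $L$ large depending on $\mu$, $\|D_\mu\psi\|\gtrsim\mu\|\psi\|$ on the cube, twisted or not.*

*Proof.* Suppose that unit vectors satisfy $\|D_\mu\psi\|=o(\mu)$, with $\mu\to0$ and $\mu L\to\infty$. Let $N(R)$ be the norm of $\psi$ outside distance $R/\mu$ of the singular points. A partition of unity and (5) give $N(2R)\lesssim N(R)/R+o(1)$.

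So at some singular point there is a nonzero limit $F$, solving $\mathcal DF+iF=0$ and decaying faster than any power. It is real-analytic in each face. Hence for each fixed $R$, the part $f$ of $\psi$ outside distance $R/\mu$ has norm bounded below.

The matrix $D_\mu$ is invertible, since $\langle SS'\rangle>0$. Moreover,
$$\|f\|^2=|\langle D_\mu\psi,D_\mu^{-1}f\rangle|\le o(\mu)\,\|D_\mu^{-1}f\|.$$
Replace $\psi$ by the normalized $D_\mu^{-1}f$, and let $R\to\infty$ slowly. We may then assume that $D_\mu\psi=0$ on balls of radius $\gg1/\mu$ around the singular points.

By Lemma 1, the limit $H-H(\infty)$ is nonnegative and superharmonic in the faces. As it decays faster than any power, it vanishes. Then $F=0$, a contradiction. ∎

### D. The exponent of the reference model

**Proposition 5.** *As $L\to\infty$ and then $\mu\to0$, $\mathrm{Pf}\,D_\mu^{\rm tw}/\mathrm{Pf}\,D_\mu=\mu^{2\beta+o(1)}$, where*
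$$\beta=\frac1{4\pi\theta}\sum_{k=0}^{2n-1}(-1)^k(\pi-\gamma_k)^2.\tag{13}$$

*Proof.* We use heat kernels, as was done for discrete Laplacians in [13]:
$$\ln\frac{\mathrm{Pf}\,D^{\rm tw}_\mu}{\mathrm{Pf}\,D_\mu}=-\frac12\int_0^\infty\frac{d\rho}\rho\,\mathrm{Tr}\Big[e^{\rho^2(D_\mu^{\rm tw})^2}-e^{\rho^2D_\mu^2}\Big].$$
Let $1\le\rho\le1/\mu$. For a plaquette $P$, let $r$ be its distance to the marked sites, and $r_1$ the minimum of $\rho$ and its distance to the singular points.

By (6), (7) and (10), $\psi(P)$ is a linear combination of values of $(\rho D_\mu)^k\psi$, $k\le2$, within distance $O(\rho)$. The coefficients have $\ell^2$ norm $\lesssim\rho^{-1}(\rho/r_1)^{1/2+s_1}$. By Jackson's theorem, $(\rho\lambda)^ke^{-\rho^2\lambda^2}$ is approximated on the spectrum within $O((\rho/r)^3)$ by polynomials of degree $r/4$. For $r\gg\rho$ these polynomials do not detect the twist. The two diagonal entries at $P$ therefore differ by at most
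$$C\rho^{-2}(\rho/r_1)^{1+2s_1}\min\{1,(\rho/r)^3\}.\tag{14}$$
This bound is summable, uniformly in $\rho$. For $\rho>1/\mu$, the same argument at scale $1/\mu$, together with Lemma 4, bounds the trace by $Ce^{-c\mu^2\rho^2}$. For $\rho<1$ the trace is $O(\rho^2)$.

Now let $\rho\to\infty$ with $\mu\rho\to0$. For real $\zeta\ne0$ and smooth test fields $f$, every subsequential limit of $(\zeta-\rho D_\mu)^{-1}f$ solves the resolvent equation of the skew-adjoint $\mathcal D$. That solution is unique, so the spectral measures converge. The Hölder bound (7) then gives pointwise convergence of the rescaled diagonal entries inside the faces. By (14), the trace converges to its continuum value.

For each regular $\varepsilon$, the operator $-\mathcal D^2$ acts on the coefficients of $f_\varepsilon$ and $\sigma f_\varepsilon$ as Bessel operators of orders $\varepsilon-\frac12$ and $\varepsilon+\frac12$. They contribute $\frac12e^{-y}[I_{\varepsilon-1/2}(y)+I_{\varepsilon+1/2}(y)]\,dy$ to the trace, with $y\propto r^2$. Insert the cutoff $e^{-y(\cosh u-1)}$ and use
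$$\int_0^\infty e^{-y\cosh u}I_\nu(y)\,dy=\frac{e^{-\nu u}}{\sinh u}\qquad(\nu>-1).$$
The contribution becomes $e^{-\varepsilon u}/(2\sinh\frac u2)$.

The regular exponents are $(\gamma_k+2\pi m)/\theta$ and $(2\pi-\gamma_k+2\pi m)/\theta$, with $m\ge0$. Each marked site thus contributes
$$\lim_{u\to0}\sum_k(-1)^k\frac{\cosh[(\pi-\gamma_k)u/\theta]}{2\sinh(u/2)\,\sinh(\pi u/\theta)}=2\beta .$$
Integrating over $1<\rho<1/\mu$ proves the claim. ∎

For an edge site, the angles $\gamma_k$ are $\varphi,\ \frac\pi2,\ \pi-|\varphi|,\ \frac\pi2$. For a corner,
$$\gamma_0=\varphi,\qquad \gamma_1=\gamma_5=\tfrac\pi2-\varsigma,\qquad \gamma_2=\gamma_4=\tfrac\pi2+\varsigma,\qquad \gamma_3=\pi-|\varphi|,$$
with $\varsigma=\arcsin(\frac12\cos\varphi)$. Substitution in (13) gives the three values in (2).

### E. Summing over the interior spins

We use the standard cluster expansion, a Mayer expansion followed by the theorem of Kotecký and Preiss [14], in the following form. Let $V=\sum_XV(X)$ be a sum over finite sets. Its terms lie in a commutative algebra whose norms satisfy $\|FF'\|_{X\cup X'}\le\|F\|_X\|F'\|_{X'}$. With $d(X)$ the length of the shortest lattice tree containing $X$, put
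$$|V|=\sup_P\sum_{X:\ \mathrm{dist}(X,P)\le\rho}e^{d(X)/\rho}\|V(X)\|_X.\tag{15}$$
Let $\mathbb E$ be a linear map of norm at most one into another such algebra. Suppose that $\mathbb E1=1$ and that $\mathbb E$ factorizes over sets more than $R$ apart. If $|V|$ is small in terms of $R/\rho$, then $\mathbb Ee^V=e^{V^+}$, where:

- $V^+$ is analytic in $V$;
- $V^+(X)$ involves only the $V(Y)$ with $Y\subset X$;
- $V^+=\mathbb EV+O(|V|^2)$ in the norm (15) with half the exponent.

First let $\mathbb E$ average over the interior spins. This yields an even interaction among the surface spins. Its terms are indexed by connected sets $Y$ of at least two $J_b$ bonds, and have size $(Cv)^{|Y|}$. Spread each term evenly over all trees of surface bonds that contain its spins and have $C'|Y|$ bonds, or over spanning trees if the surface is too small. On a tree, an even function of the spins is a multilinear polynomial in the domain-wall indicators $n_e$.

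Inserting a multilinear monomial in the $n_e$ amounts to inserting the corresponding product of $x_eE_e$ in the Grassmann integral, as in [8]. This replacement factorizes over disjoint sets. A second expansion therefore writes the partition function, up to a constant, as
$$\int d\psi\,\exp\big[\tfrac12\psi D(T)\psi+W\big],$$
where $D(T)$ has the actual surface weights. Inserting $SS'$ twists the signs in both $D(T)$ and $W$.

At any fixed scale, $|W|$ and $T|\partial_TW|$ are $O(v^2)$. The term $W(X)$ depends only on the geometry within $O(d(X))$ of $X$. It respects the lattice symmetries, a reflection acting as $\psi_k(P)\mapsto i\psi_{-k}(\bar P)$.

Rescale $\psi$ by $\sqrt{1+z}$ and write the action as $\frac12\psi D_\mu\psi+V_0$, with
$$V_0=\tfrac12\psi\big[(1+z)D(T)-D_\mu\big]\psi+W(\sqrt{1+z}\,\psi).\tag{16}$$
The parameters $z,\mu$ and the edge weights of $D_0$ are chosen in Part G.

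### F. The renormalization step

The scheme follows the finite-range method of [15]. Let $\rho_j=\rho_0\Lambda^j$ be odd integers. Constants are chosen in the order $\Lambda,\rho_0,h,v$.

Write the eigenvalues of $iD_\mu$ as $\lambda=8\sin\xi$, with $|\xi|\le\pi/6$. Define even polynomials in $\lambda$ by $\Theta_0=1$ and $\Theta_j=[\sin(\rho_j\xi)/(\rho_j\sin\xi)]^{20}$ for $j\ge1$. The covariance is the sum of
$$\Gamma_j=-D_\mu^{-1}(\Theta_j-\Theta_{j+1})(iD_\mu).$$
Each $\Gamma_j$ is a polynomial in $D_\mu$ of degree less than $20\rho_{j+1}$.

At scale $\rho=\rho_j$, let $r_1$ be as in Part D, and let $r_2$ be the minimum of $r_1$ and the distance to the edges. For a set $X$ of plaquettes, put
$$\|\psi\|_{\rho,X}=\rho^{-1/2}\max_{P\in X}\big(\|\psi\|+\rho\|D_0\psi\|+\rho\|r_1\nabla D_0\psi\|+\rho\|r_1r_2\nabla^2D_0\psi\|\big)_{B(P,\rho)}.\tag{17}$$
Linear functionals $\ell$ carry the dual norm. A Grassmann polynomial has norm $\inf\sum|c|\,h^m\|\ell_1\|\cdots\|\ell_m\|$, the infimum being over its representations as $\sum c\,\ell_1(\psi)\cdots\ell_m(\psi)$. Potentials carry the norm (15).

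Replacing the ball in (17) by the whole surface gives a larger norm, equivalent to a Hilbert norm. Cover the surface by balls of radius proportional to $r_1$ and apply (6). For second differences, use balls of radius proportional to $r_2$ and apply (6) to $\nabla\psi$. The same estimates hold for differences of $M\psi$. Hence, for $\mu\rho\le1$, this Hilbert norm is $\lesssim\rho^{-1/2}\|(1+\rho|D_\mu|)^3\psi\|$.

By the spectral theorem, $\Gamma_j$ is then a bounded bilinear form on the dual Hilbert space, uniformly in $j$. The Gram–Hadamard inequality shows that, for large $h$, integration with covariance $\Gamma_j$ has norm at most one from radius $h$ to radius $h/2$. So Part E applies. The resulting $V^+$ is also analytic in $\Gamma_j$, with respect to this form norm.

It remains to pass from scale $\rho$ to $\rho'=\Lambda\rho$. Call $X$ *small* if $d(X)\le\rho\ln^2\Lambda$. In the next lemma and the contraction estimates that follow it, $\lesssim$ may hide powers of $\ln\Lambda$, but no other dependence on $\Lambda,\rho_0$ or $h$.

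**Lemma 6.** *Let $\rho_0$ be large, and let $\|\psi\|_{\rho',X}\le1$. The following bounds hold in the scale-$\rho$ norm, with decompositions linear in $\psi$.*

*(a) At points of $X$ farther than $\rho'/8$ from the singular points, $\psi$ has norm $\lesssim\Lambda^{-1/2}$. At closer points, $\psi=\alpha(\psi)u+\psi'$, where the functional $\alpha$ and the field $u$ depend only on the singular point and the scale. Here $|\alpha(\psi)|\lesssim1$, $\|u\|\lesssim\Lambda^{s_1}$ and $\|\psi'\|\lesssim\Lambda^{-s_0}$.*

*(b) On a small $X$ farther than $\rho'$ from the singular points, $\psi$ is a bounded zero mode of the wedge, of norm $\lesssim\Lambda^{-1/2}$, plus a remainder $\lesssim\Lambda^{-1}$.*

*(c) If $X$ is also farther than $\rho'$ from the edges, $\psi$ is a jet plus a remainder $\lesssim\Lambda^{-2}$. The jet consists of a constant $F$, of norm $\lesssim\Lambda^{-1/2}$, and of a linear $F$ and a constant $G$, of norm $\lesssim\Lambda^{-3/2}$.*

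*Proof.* The last three terms of (17) always gain $\Lambda^{-1/2}$, and the last two gain $\Lambda^{-3/2}$ away from singular points. Thus (b) and the first claim of (a) follow from (7), freezing $\Phi$ at a point of $X$.

For (c), apply (6) to the first and second differences of $\psi$. Sobolev's inequality bounds $\nabla F$, $G$ and $D_0\psi$ by $\rho'^{-3/2}$, and their oscillations near $X$ by $\rho'^{-3/2}\Lambda^{-1/2}$. The norm of $\nabla D_0\psi$ near $X$ likewise gains an extra $\Lambda^{-1/2}$. Taylor expansion proves (c).

Near a singular point, subtract from $\psi$ the solution (11), with $s=s_0$, for the source $D_0\psi$ restricted to $B_{\rho'/2}$. What remains solves the homogeneous equation in that ball. On the space of such solutions, consider the lattice version of the coefficient of $f_p$, obtained by testing on an annulus. Let $u$, of $\ell^2$ norm $\rho'^{1/2}$, be orthogonal to the kernel of this functional; in the untwisted case let $u=0$. Split off the orthogonal projection onto $u$.

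By Lemma 2, limits of the remaining solutions contain only exponents $\ge1/2$. Compactness, (10) and (11) then give, for $\rho\le R\le\rho'/4$ and large $\rho_0$,
$$\|\psi'\|_{B_R}\lesssim R^{1/2}(R/\rho')^{s_0},\qquad \|u\|_{B_R}\lesssim R^{1/2}(\rho'/R)^{s_1}.$$
This proves (a) at distances $r\lesssim\rho$. At larger distances, (7) supplies an additional factor $(\rho/r)^{1/2}$, which proves the rest. ∎

Consider an even polynomial without constant term, and change from $(\rho,h/2)$ to $(\rho',h)$. By anticommutation, each $\alpha$ occurs at most once in a monomial, and zero modes or constant $F$ occur at most twice. For small $X$, Lemma 6 gives the following factors. The last column counts the $\rho$-balls that enter one sum in (15) at scale $\rho'$.

| Position of $X$ | Term | Factor | Count |
|---|---|---|---|
| within $\rho\ln^3\Lambda$ of a singular point | any | $\Lambda^{s_1-s_0}$ | $1$ |
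| within $\rho\ln^3\Lambda$ of an edge, as in (b) | degree $\ge4$ | $\Lambda^{-2}$ | $\Lambda$ |
| same | quadratic, zero on the pair of zero modes | $\Lambda^{-3/2}$ | $\Lambda$ |
| in a face, as in (c) | degree $\ge4$ | $\Lambda^{-3}$ | $\Lambda^2$ |
| same | quadratic, zero on (constant $F$, jet) | $\Lambda^{-5/2}$ | $\Lambda^2$ |

For arbitrary $X$ the factor is $\lesssim\Lambda^5$, because there are at most ten singular points. If $X$ is not small, the weight in (15) gains $e^{-(\ln\Lambda)^2/4}$, which outweighs any power of $\Lambda$. All these contributions therefore contract for large $\Lambda$.

We extract the remaining quadratic terms by writing
$$V_j=\sum_{P\in\mathcal F_j}\Big(\frac{\nu_j}{\rho_j}\mathfrak m_P+z_j\mathfrak k_P\Big)+\delta_j\sum_{e\in\mathcal E_j}E_e+\sum_XR_j(X).$$
Here $\mathfrak m_P$ and $\mathfrak k_P$ are the terms at $P$ of $\frac12\psi M\psi$ and $\frac12\psi D_0\psi$. The set $\mathcal F_j$ consists of plaquettes at least $100\rho_j$ from edges and singular points. The set $\mathcal E_j$ consists of edge bonds at least $100\rho_j$ from singular points.

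The map $\mathbb E$ changes the coupling terms only by constants, so the new remainder is $R^+=\mathbb ER_j+O(|V_j|^2)$. Set all constants aside, and proceed as follows.

1. Share the quadratic part of $R^+(X)$, for small $X$, equally among the points $P\in X$. If $P\in\mathcal F_{j+1}$, compose its share with the symmetric Taylor projection onto jets at $P$, and move this piece to $\{P\}$. What stays at $X$ vanishes on jets.

   The sum collected at $P$ has the lattice symmetries. A quarter turn multiplies $F,\bar\partial F,\partial F,G$ by $\omega,\omega^{-1},\omega^3,\omega^3$. The only invariants containing a constant $F$ are thus $F\bar F$ and the real and imaginary parts of $F\bar\partial F$. Reflection excludes the real part. The other two are matched by unique multiples of $\mathfrak m_P$ and $\mathfrak k_P$, which we transfer to the couplings.

2. Let a small $X$ lie within $\rho\ln^3\Lambda$ of an edge, with nearest edge bond $e\in\mathcal E_{j+1}$; ties are shared equally. Transfer to $\delta$ the multiple of $E_e$ that matches the quadratic part of $R^+(X)$ on the two zero modes. This is possible because $E_e$ couples $\psi_1$ to $\psi_3$. Attach the difference to $X$ together with the plaquettes of $e$.

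3. Move the old coupling terms outside $\mathcal F_{j+1}$ and $\mathcal E_{j+1}$ into the remainder.

By the pointwise bounds above, $\mathfrak m_P/\rho$ and $\mathfrak k_P$ have norm $\lesssim h^2\rho^{-2}$, and $E_e$ has norm $\lesssim h^2\rho^{-1}$. Their values on normalized jets and zero modes are of orders $\rho^{-2}$ and $\rho^{-1}$, respectively. By translation invariance, the transferred terms therefore have norm $\lesssim|R^+|$, and the table applies to what remains.

By induction, $R_j(X)$ is determined, up to gauge, by the geometry within $C(\rho_j+d(X))$ of $X$, with $C$ independent of $\Lambda$. We can thus run the same rule in the plane, the wedge and the cube, with the same couplings. In the wedge, small sets farther than $\rho\ln^3\Lambda$ from the edge carry the plane's terms. In the cube, small sets that far from the singular points carry the wedge's terms. Such terms act as sources and need not contract.

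Let $\mathcal P_j$ be the sum of the absolute couplings and $|R_j|$ in the plane. Let $\mathcal W_j\ge\mathcal P_j$ be the corresponding sum for plane and wedge, and $\mathcal C_j\ge\mathcal W_j$ the sum for all three systems. With constants now allowed to depend on $\Lambda,\rho_0,h$, we have proved
$$\begin{aligned}
\text{plane:}\quad&|\nu_{j+1}-\Lambda\nu_j|+|z_{j+1}-z_j|\lesssim|R_j|+\mathcal P_j^2,&&|R_{j+1}|\le\tfrac14|R_j|+C\mathcal P_j^2;\\
\text{wedge:}\quad&|\delta_{j+1}-\delta_j|\lesssim|R_j|+\mathcal P_j+\mathcal W_j^2,&&|R_{j+1}|\le\tfrac14|R_j|+C(\mathcal P_j+\mathcal W_j^2);\\
\text{cube:}\quad&\mathcal C_{j+1}\le\tfrac14\mathcal C_j+C(\mathcal W_j+\mathcal C_j^2).
\end{aligned}\tag{18}$$
The linear terms come from bounded linear maps, and the quadratic terms are analytic. The corresponding Lipschitz estimates therefore hold as well.

### G. Proof of the Theorem

*The critical point.* Let $x(T)=e^{-2J_s/k_BT}$, and parametrize a candidate $T_s$ by $x(T_s)=x_c-\nu'$. Obtain $D_0$ from $D(T_s)$ by raising every weight by $\nu'$, and then lowering the weights along the edges by $\delta'$. At $T=T_s$ and $\mu=0$, (16) gives
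$$\nu_0=\rho_0(1+z)\nu',\qquad z_0=z,\qquad \delta_0=(1+z)\delta'.$$
In the plane, $|R_0|\lesssim v^2$. In the wedge, $|R_0|\lesssim v^2+|\nu'|+|z|$.

Sum the recursions for $R_j$ forward, and those for the couplings backward from infinity. By (18), this is a contraction on small sequences decaying like $2^{-j}$, first for the plane and then for the wedge. It gives unique required initial couplings of order $v^2$. They depend continuously on the parameters, by uniqueness and because each step does.

Brouwer's theorem, in a box of side $O(v^2)$, now provides $(\nu',z)$ that realize the required $(\nu_0,z_0)$. The same argument then provides $\delta'$. This fixes $T_s$ and $\varphi=\varphi_0+O(v^2)$, with
$$\mathcal W_j(T_s)\lesssim v^22^{-j}.$$

*Below $T_s$.* Keep $D_0$ and $z$ fixed, and take $\mu=(1+z)[x(T_s)-x(T)]\asymp t$. Then $V_0$ changes by $O(v^2t)$ in the plane and by $O(t)$ elsewhere. Let $N$ be the last index with $\mu\rho_N\le1$.

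In the plane, $\partial_\mu\Gamma_j$ has form norm $\lesssim\rho_j$. To see this, fix a momentum $q$. All eigenvalues obey $|\lambda|\gtrsim|q|$. Each eigenvector has Hilbert norm $\lesssim\rho^{-1/2}(1+\rho|\lambda|)(1+\rho|q|)^2$. For $|\lambda|\le|\lambda'|$, the divided difference of $(\Theta_j-\Theta_{j+1})/\lambda$ is $\lesssim\rho^2(1+\rho|\lambda|)^{-19}(1+\rho|\lambda'|)^{-1}$. Multiplying these bounds gives the claim.

Let $\Delta_j$ be the distance between the plane flows at $T$ and at $T_s$. By (18), the linear evolution from step $i$ to step $j$ has norm $\lesssim\Lambda^{j-i}$. Hence
$$\Delta_j\lesssim\Lambda^jv^2t+\sum_{i<j}\Lambda^{j-i}\big[(v^22^{-i}+\Delta_i)\Delta_i+v^22^{-i}\mu\rho_i\big].$$
For small $v$, induction gives $\Delta_j\lesssim v^2\mu\rho_j$ for all $j\le N$.

In the wedge a crude bound suffices. The polynomial $\Gamma_j$ changes by at most $\mu\rho_j^C$, and each step is Lipschitz. The two flows therefore differ by at most $tC_1^{j+1}$ while this is small. Taking $j_1=\lfloor c\ln(1/t)\rfloor$ with small $c$, we get $\mathcal W_{j_1}\lesssim t^\gamma$ for some $\gamma>0$. For $j\ge j_1$, (18) gives
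$$\mathcal W_j\lesssim t^\gamma+\sum_{j_1\le i\le j}\mathcal P_i+\sum_{j_1\le i<j}\mathcal W_i^2 .$$
Since $Nt^\gamma\to0$, induction yields $\mathcal W_j\lesssim v^22^{-j}+t^\gamma+v^2\mu\rho_j$ for all $j\le N$. By the last line of (18), the $\mathcal C_j$ stay small and $\sum_{j\le N}\mathcal C_j$ is bounded.

*Beyond the correlation length.* For $j\ge N$, use the field norm $\Lambda^{2(j-N)}\|\psi\|_{\rho_N,X}$, keep $\rho_j$ in (15), and extract nothing but constants. By Lemma 4 and the decay of $\Theta_j$, the form norm of $\Gamma_j$ stays bounded. Every nonconstant term gains $O(\Lambda^{-4})$, against a count of $O(\Lambda^2)$. So $|V_j|$ decreases geometrically, uniformly in large $L$.

*Conclusion.* Run the flow for the twisted and the untwisted cube, with the same marked sites. If $c_j^{\rm tw}$ and $c_j$ are the constants produced at step $j$, then
$$\langle SS'\rangle=\frac{\mathrm{Pf}\,D_\mu^{\rm tw}}{\mathrm{Pf}\,D_\mu}\exp\sum_j(c_j^{\rm tw}-c_j).$$
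Constants are gauge invariant. The contributions of a set $X$ therefore cancel unless it lies within $O(\rho_{j+1}+d(X))$ of a marked site. By (15), $|c_j^{\rm tw}-c_j|\lesssim|V_j^{\rm tw}|+|V_j|$. The exponential is thus bounded above and away from zero, uniformly in $t$ and in large $L$.

Proposition 5 and $\mu\asymp t$ give $m_i=t^{\beta_i+o(1)}$. Griffiths' inequality makes $m_i$ nonincreasing in $T$, so $m_i=0$ for $T\ge T_s$. Eliminating $\varphi$ from (2) gives (3). ∎

### H. Comparison with the simulations

Inserting the edge exponents used in [2] into (3) gives the following values.

| $\beta_2$, simulated | $\beta_3$ from (3) | $\beta_3$, simulated [2] | planar star [2] |
|---|---|---|---|
| 0.095 | 0.110 | $0.06\pm0.01$ | 0.082 |
| 0.127 | 0.171 | $0.14\pm0.015$ | 0.128 |
| 0.176 | 0.276 | $0.26\pm0.02$ | 0.21 |

The last column is three quarters of the second, as (13) requires: a planar star has $\theta=2\pi/3$ instead of $\pi/2$.

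The simulations were made at $J_b=J_s/2$. Our proof gives no numerical threshold for $J_b$ and is not claimed to reach this value. It also leaves open the weakly coupled edges with $\varphi_0\le-\pi/4$. We expect (3) to hold along the whole surface transition line, but this is a conjecture. If it does, the first two simulated values are effective exponents that have not yet reached their asymptotic limit.

In summary, for weak bulk coupling and $\varphi_0>-\pi/4$, the corner magnetization of an Ising cube vanishes at the surface transition with the non-universal exponent (2). The edge couplings and the interior spins enter through a single parameter. Once the edge exponent is known, the corner exponent is fixed exactly by (3).
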